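\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}^d}
\newcommand{\Z}{\mathbb{Z}^d}
\newcommand{\T}{\mathbb{T}^d}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\dist}[1]{\|#1\|_{\mathbb{T}}}

\begin{document}

\title[Pseudo-differential operators on quantum tori]{Arithmetic mapping properties of pseudo-differential operators on quantum tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a necessary and sufficient condition for all pseudo-differential operators with symbols in a H\"ormander class $S^n_{\rho,\delta}$, $\delta\le\rho$, $\delta<1$, to be bounded on $L_p$ of a quantum torus $\T_\theta$. It covers every dimension, every $\theta$ and all endpoints, and it is a Diophantine condition on $\theta$. On an irrational two-torus the critical order is $-2(1-\max\{\rho,1/\mu\})|\frac12-\frac1p|$, where $\mu$ is the irrationality exponent. For $\delta>0$ and $p\ne2$, the operators of class $S^0_{1,\delta}$ are all bounded if and only if $\theta$ is rational. As an application, we settle the same problem on quantum Euclidean spaces for $\rho>0$.
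\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

A pseudo-differential operator on the torus $\T$ multiplies each character $e^{2\pi{\rm i}m\cdot s}$ by a function $\sigma(s,m)$, its symbol. H\"ormander's class $S^n_{\rho,\delta}$ is defined by the estimates
$$|D_s^\beta D_\xi^\kappa\sigma(s,\xi)|\le C_{\beta,\kappa}(1+|\xi|)^{n+\delta|\beta|_1-\rho|\kappa|_1}.$$
Regularity theory for partial differential equations requires knowing for which orders $n$ these operators are bounded on $L_p$. Throughout the paper we assume
$$0\le\delta\le\rho\le1,\qquad\delta<1,\qquad 1<p<\infty,\qquad p\ne2,$$
and we put
$$\gamma=\Big|\frac12-\frac1p\Big|,\qquad n_F=-d(1-\rho)\gamma .$$
In the commutative case the answer is Fefferman's theorem: all these operators are bounded if and only if $n\le n_F$. See \cite{Fef,AH} for the estimate and \cite{Wainger} for the examples showing that it is optimal.

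\medskip

Connes \cite{Connes} introduced a calculus on the quantum torus $\T_\theta$, in which a symbol is a function $\sigma:\R\to\T_\theta$ acting by left multiplication. Its $L_2$-theory is well understood \cite{GJP,HLP}. For $p\ne2$ there are two partial substitutes for Fefferman's theorem. Xia and Xiong \cite{XX} proved that the operators of class $S^0_{1,\delta}$ are bounded on the column Triebel--Lizorkin spaces $F_p^{\alpha,c}$. This does not give boundedness on $L_p$, which is the mixture of the column and row spaces. Gonz\'alez-P\'erez, Junge and Parcet \cite{GJP} obtained $L_p$-boundedness for smaller classes $\Sigma^0_{1,\delta}$, whose definition involves an additional, twisted derivative. They also gave estimates for $\rho<1$, which they describe as nonoptimal.

These results hold uniformly in $\theta$, as do the completely bounded norms of Fourier multipliers \cite{CXY}. Ricard \cite{Ricard} showed that the bounded multipliers do depend on $\theta$, and Chen and Hong \cite{CH} recently found that Calder\'on's commutator theorem holds on $\T_\theta$ only for rational $\theta$. To our knowledge, neither the optimal order for $L_p$-boundedness nor the case of $S^0_{1,\delta}$ with $\delta>0$ was known for any irrational $\theta$.

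\medskip

We now describe our results. Write $|\cdot|$ for the maximum norm on $\R$, and $\dist{s}$ for the distance from $s$ to $\Z$. For $S,R>0$ consider the Bohr set
$$B(S,R)=\{m\in\Z:\ |m|\le S,\ \dist{\theta m}\le1/R\},\qquad b(S,R)=\#B(S,R),$$
and define
\begin{equation}\label{KJI}
K(R)=\big(R^d\,b(R,R)\big)^{\frac12},\qquad J(S,R)=\frac{K(R)}{b(S,R)},\qquad I(S,R)=\min\Big\{\Big(\frac RS\Big)^d,\,J(S,R)\Big\}.
\end{equation}
Our main result (Theorems \ref{thm:suff} and \ref{thm:nec}) is that \emph{all operators with symbols in $S^n_{\rho,\delta}$ are bounded on $L_p(\T_\theta)$ if and only if one of the following conditions holds:}
\begin{enumerate}[\rm(a)]
\item $n<n_F$;
\item $n=n_F$ \emph{and} $\delta=0$;
\item $\displaystyle\sup_{R\ge1}R^{\,n}J(R^\rho,R)^\gamma<\infty$.
\end{enumerate}

For rational $\theta$ this is Fefferman's theorem. For irrational $\theta$ it departs from that theorem in both directions. Let $d=2$, let $\vartheta=\theta_{12}$ be irrational and let $\delta>0$. Then the class of order $n_F$ is bounded on $L_p$ exactly when
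$$\inf_{a\in\mathbb Z,\ q\ge1}q^{1/\rho}\Big|\vartheta-\frac aq\Big|>0 .$$
So the endpoint always fails for $\rho>\frac12$, and for $\rho=\frac12$ it characterizes the badly approximable numbers. On the other hand, the critical order is
$$-2\big(1-\max\{\rho,1/\mu\}\big)\gamma,$$
where $\mu$ is the irrationality exponent of $\vartheta$. For $\rho<1/\mu$ this is strictly better than Fefferman's order, even for scalar symbols. In dimension $d$, the critical order is $-d\min\{1-\rho,\frac12\}\gamma$ for almost every $\theta$.

For $\rho=1$ and $\delta>0$, the class $S^0_{1,\delta}$ is bounded on $L_p(\T_\theta)$ only for rational $\theta$. Hence the column spaces in \cite{XX} cannot be replaced by the mixture spaces, and the classes $\Sigma$ in \cite{GJP} cannot be replaced by H\"ormander's classes. On quantum Euclidean spaces even $S^0_{1,0}$ fails (Theorem \ref{thm:moyal}). We do not treat $\delta=1$ or $\delta>\rho$.

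\medskip

The proof shows that an operator living at frequency $R$, whose symbol varies on the scale $S$, has $L_p$-norm at most $I(S,R)^\gamma$ up to a constant, and that this is attained. It starts from a sharp Bernstein inequality, in which $K(R)$ replaces the commutative constant $R^d$ (compare \cite{RST}). Several ingredients have antecedents. The upper bound in that inequality is related to the bound for Pauli observables by the Lov\'asz number \cite{GHG}. The lower bound uses the split lattice behind the $SO(d,d;\mathbb Z)$-action of Rieffel and Schwarz \cite{RS}. The reduction to elementary symbols follows Coifman and Meyer \cite{CM}. Dyadic pieces are summed by a $\BMO$ argument in the spirit of \cite{PRS}; see \cite{FHW} for a noncommutative argument of this kind. The failure of the endpoint reflects the role of $R$-boundedness for operator-valued multipliers \cite{CP}.

\medskip

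Section \ref{sec:prelim} contains preliminaries, and section \ref{sec:def} reduces general symbols to elementary ones. The Bernstein inequalities are in section \ref{sec:bern}. Sections \ref{sec:suff} and \ref{sec:nec} prove the two halves of the main result, and section \ref{sec:app} gives the applications.

We write $A\lesssim B$ if $A\le cB$, and $A\approx B$ if also $B\lesssim A$. The constant may depend on $d,p,\rho$, on fixed cutoff functions, and on the symbol and the hypotheses under consideration. It never depends on the scales $S$ and $R$.

\section{Preliminaries on quantum tori}\label{sec:prelim}

\subsection{Polynomials and Fourier multipliers}
Let $d\ge2$, let $\theta$ be a real skew-symmetric $d\times d$ matrix, and write $\e(t)=e^{2\pi{\rm i}t}$. We call $\theta$ rational if all its entries are. The $C^*$-algebra $\mathcal A_\theta$ is generated by unitaries $W_m$, $m\in\Z$, with
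$$W_mW_k=\e(\tfrac12m\cdot\theta k)\,W_{m+k},\qquad W_m^*=W_{-m}.$$
It has a tracial state $\tau$ with $\tau(W_m)=0$ for $m\ne0$. The associated von Neumann algebra is $\T_\theta$, and $L_p=L_p(\T_\theta)$; see \cite{CXY,XXY}. A polynomial is a finite sum $x=\sum\widehat x(m)W_m$. We write $\spec x$ for the support of $\widehat x$, and $\deg x=\max\{|m|:m\in\spec x\}$.

The translations are the automorphisms $\alpha_s(W_m)=\e(m\cdot s)W_m$, with generators $\partial_1,\dots,\partial_d$. Note that
\begin{equation}\label{inner}
W_m\,y\,W_m^*=\alpha_{-\theta m}(y).
\end{equation}
The classical Bernstein inequality, applied to $s\mapsto\alpha_s(x)$, shows that if $\deg x\le N$, then
\begin{equation}\label{bernstein}
\|\partial^\beta x\|_\infty\le(2\pi N)^{|\beta|_1}\|x\|_\infty,\qquad\|\alpha_s(x)-x\|_\infty\le2\pi dN\dist{s}\|x\|_\infty .
\end{equation}
For $N\in\mathbb N$, let $\mathcal F_N(y)=\int_{\T}F_N(s)\alpha_s(y)\,ds$ be the Fej\'er mean. It has degree at most $N$. The kernel $F_N$ is nonnegative, has integral one, and satisfies $F_N(s)\gtrsim N^d$ for $\dist s\le\frac1{2N}$.

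Given a real $\psi\in C_c^\infty(\R)$, $S\ge1$ and $q\in\Z$, let $\Delta_q$ be the Fourier multiplier with symbol $\psi(\xi/S-q)$. Thus
\begin{equation}\label{Delta}
\Delta_qx=\int_{\R}\widehat\psi(t)\,\e(-q\cdot t)\,\alpha_{t/S}(x)\,dt .
\end{equation}
Put $A_S(y)=\int_{\R}|\widehat\psi(t)|\,\alpha_{t/S}(y)\,dt$.

\begin{lem}\label{lem:square}
We have $\sum_q(\Delta_qx)^*\Delta_qx\lesssim A_S(x^*x)$ and $\sum_q\Delta_qx\,(\Delta_qx)^*\lesssim A_S(xx^*)$.
\end{lem}

\begin{proof}
By \eqref{Delta}, the $\Delta_qx$ are the Fourier coefficients of the periodic function
$$t\mapsto\sum_{k\in\Z}\widehat\psi(t+k)\,\alpha_{(t+k)/S}(x).$$
Apply the operator-valued Plancherel formula and Cauchy--Schwarz inequality, using $\sup_t\sum_k|\widehat\psi(t+k)|<\infty$.
\end{proof}

\subsection{Bohr sets}
The quantities $J(S,R)$ and $I(S,R)$ of \eqref{KJI} are nonincreasing in $S$. By (i) below, all the quantities in \eqref{KJI} change by a bounded factor when $S$ or $R$ does. We use this without comment.

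\begin{lem}\label{lem:bohr}
\begin{enumerate}[\rm(i)]
\item For $S,R>0$ and $a,a'\ge1$, we have $b(aS,R/a')\lesssim(aa')^d\,b(S,R)$. Consequently
$$\sum_{|k|\le2S}(1+R\dist{\theta k})^{-d-1}\lesssim b(S,R).$$
\item If $\theta$ is rational, then $J(S,R)\approx(R/S)^d$ for $1\le S\le R$, with constants depending on $\theta$.
\item Always $J(S,R)\gtrsim1$ for $1\le S\le R$. If $J(R^\rho,R)$ is bounded, then $\theta$ is rational and $\rho=1$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Cover $\{|\xi|\le aS\}\times\{\dist s\le a'/R\}$ by $O((aa')^d)$ products of a cube of side $S$ and a cube of side $1/R$. If $(m,\theta m)$ and $(m',\theta m')$ lie in the same product, then $m-m'\in B(S,R)$. The second assertion follows by summing over dyadic $a'$.

(ii) If $N\theta$ has integer entries, then $B(S,R)$ contains $N\Z\cap[-S,S]^d$, so $b(S,R)\approx S^d$.

(iii) We have $J(S,R)\ge J(R,R)=(R^d/b(R,R))^{1/2}\gtrsim1$. Suppose that $b(R,R)\gtrsim R^d$, and let $\mathbf e$ be a vector of the canonical basis. Some line parallel to $\mathbf e$ contains $\gtrsim R$ points of $B(R,R)$. For large $R$, two of them differ by $q\mathbf e$ with $1\le q\lesssim1$, and $\dist{q\theta\mathbf e}\le2/R$. Letting $R\to\infty$, we see that $\theta\mathbf e$ is rational. Finally, (ii) forces $\rho=1$.
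\end{proof}

\subsection{BMO}
Let $\mathcal N=L_\infty(\T)\overline\otimes\T_\theta$. The map $x\mapsto\widetilde x$, where $\widetilde x(s)=\alpha_s(x)$, is an isometry from $L_p$ into $L_p(\mathcal N)$. For $f\in L_2(\mathcal N)$ put
$$\|f\|_{\BMO^c}=\Big\|\int_{\T}f\Big\|_\infty+\sup_Q\Big\|\frac1{|Q|}\int_Q(f-f_Q)^*(f-f_Q)\Big\|_\infty^{\frac12},$$
where $Q$ runs over the dyadic cubes of $[0,1)^d$ and $f_Q$ is the mean of $f$ on $Q$. Let $\|f\|_{\BMO}=\max\{\|f\|_{\BMO^c},\|f^*\|_{\BMO^c}\}$. This is equivalent to the martingale $\BMO$ norm of the dyadic filtration. Musat's theorem \cite{Musat} gives, with equivalent norms,
\begin{equation}\label{musat}
\big(L_2(\mathcal N),\BMO\big)_{1-2/p}=L_p(\mathcal N),\qquad2<p<\infty,
\end{equation}
for the complex method.

\section{Pseudo-differential operators and elementary operators}\label{sec:def}

The class $S^n_{\rho,\delta}$ is the Fr\'echet space of smooth functions $\sigma$ from $\R$ to the smooth elements of $\mathcal A_\theta$ such that
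$$\|\partial^\beta D_\xi^\kappa\sigma(\xi)\|_\infty\le C_{\beta,\kappa}(1+|\xi|)^{n+\delta|\beta|_1-\rho|\kappa|_1}$$
for all multi-indices $\beta,\kappa$. For a polynomial $x$ we set
$$T_\sigma x=\sum_m\sigma(m)\,\widehat x(m)\,W_m .$$
Defining symbols on $\Z$ by difference operators, as in \cite{XX}, gives the same operators; see \cite[Appendix A]{GJP}.

\begin{defn}
Let $1\le S\le R$. An elementary operator of scale $(S,R)$ is an operator
$$Ex=\sum_{|q|\le CR/S}a_q\,\Delta_qx,\qquad\|a_q\|_\infty\le1,\quad\deg a_q\le CS.$$
It is called scalar if all the $a_q$ are scalars.
\end{defn}

Only finitely many choices of $C$ and $\psi$ will occur. Adjoints are taken in $L_2$.

\begin{lem}\label{lem:adjoint}
If $E$ is elementary, then $E^*=\int_{\R}\widehat\psi(t)\,\alpha_{t/S}\circ E_t\,dt$, where the $E_t$ are elementary of the same scale. They are scalar if $E$ is.
\end{lem}

\begin{proof}
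Let $\Delta'_q$ be defined by a function equal to $1$ on $\operatorname{supp}\psi+[-C,C]^d$. Then $E^*y=\sum_q\Delta_q(a_q^*\Delta_q'y)$. By \eqref{Delta} we may take $E_t=\sum_q\e(-q\cdot t)a_q^*\Delta'_q$.
\end{proof}

Let $\Pi_j$ be the multiplier with symbol $\phi(2^{-j}\xi)$, where $\phi\in C_c^\infty(\R\setminus\{0\})$ is real and equals $1$ for $\frac14\le|\xi|\le4$.

\begin{lem}\label{lem:decomp}
Let $\sigma\in S^n_{\rho,\delta}$. Then, on polynomials,
$$T_\sigma=\sum_{k,l\in\Z}c_{k,l}\sum_{j\ge0}2^{jn}G_{j,k,l},\qquad|c_{k,l}|\lesssim(1+|k|+|l|)^{-2d-2}.$$
Each $G_{j,k,l}$ has the form $x\mapsto W_mE(\alpha_s(x))$, with $m\in\Z$, $s\in\R$ and $E$ elementary of scale $(2^{j\rho},2^j)$. If $\sigma$ is scalar, so is $E$. If $\rho<1$, there is $j_0(k)\lesssim\log(2+|k|)$ such that $G_{j,k,l}=\Pi_jG_{j,k,l}\Pi_j$ for $j\ge j_0(k)$.
\end{lem}

\begin{proof}
Let $(\varphi_j)_{j\ge0}$ be a Littlewood--Paley resolution of the unit, with $\varphi_j$ supported in $2^{j-1}\le|\xi|\le2^{j+1}$ for $j\ge1$. Choose $\psi\in C_c^\infty((-1,1)^d)$ with $\sum_q\psi(\cdot-q)=1$, and $\psi_1\in C_c^\infty((-2,2)^d)$ equal to $1$ on $[-1,1]^d$.

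Fix $j$ and put $S=2^{j\rho}$. Since $\delta\le\rho$, the derivative $\partial^\beta D^\kappa_\xi$ of $\sigma(\xi)\varphi_j(\xi)\psi(\xi/S-q)$ is $O(2^{jn}S^{|\beta|_1-|\kappa|_1})$. We expand this function in a Fourier series on the cube $S(q+[-2,2]^d)$:
$$\sigma(\xi)\varphi_j(\xi)\psi(\xi/S-q)=2^{jn}\sum_la_{q,l}\,\e\Big(\frac{l\cdot\xi}{4S}\Big)\psi_1(\xi/S-q).$$
Here $\|\partial^\beta a_{q,l}\|_\infty\lesssim S^{|\beta|_1}(1+|l|)^{-M}$ for all $\beta$ and $M$. The exponential is the symbol of $\alpha_{l/4S}$.

Next write $a_{q,l}=\sum_k\Delta_ka_{q,l}$, with $\Delta_k$ defined by $\psi$. Dividing the symbol of $\Delta_k$ by a power of its largest coordinate, we get $\|\Delta_ka_{q,l}\|_\infty\lesssim(1+|k|+|l|)^{-M}$ for every $M$. If $m\in\Z$ and $|m-Sk|\le1$, then $W_{-m}\Delta_ka_{q,l}$ has degree at most $2S$. This gives the decomposition.

For $j\ge1$, the input and output frequencies of $G_{j,k,l}$ lie within $(|k|+6)2^{j\rho}$ of the support of $\varphi_j$. The last assertion follows.
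\end{proof}

\section{Bernstein inequalities and almost commuting frequencies}\label{sec:bern}

The constants in this section do not depend on $\theta$.

\begin{prop}\label{prop:bern}
Let $R\ge1$. If $\deg x\le R$, then $\|x\|_\infty^2\lesssim K(R)\|x\|_2^2$. If moreover $x\ge0$, then $\|x\|_\infty\lesssim K(R)\tau(x)$.
\end{prop}

\begin{proof}
Let $\chi\in C_c^\infty((-2,2)^d)$ be nonnegative and equal to $1$ on $[-1,1]^d$. Put
$$\Sigma=\sum_m\chi(m/R)\,W_m\otimes W_m^* .$$
For a unit vector $\xi\in L_2$,
$$|\langle x\xi,\xi\rangle|^2\le\|x\|_2^2\sum_m\chi(m/R)\,|\langle W_m\xi,\xi\rangle|^2\le\|x\|_2^2\,\|\Sigma\| .$$
The commutation relations give
$$\Sigma^*\Sigma=\sum_k\Big(\sum_m\chi\Big(\frac mR\Big)\chi\Big(\frac{m+k}R\Big)\e(-m\cdot\theta k)\Big)W_k\otimes W_{-k}.$$
The inner sum vanishes for $|k|>4R$, and by Poisson summation it is $O(R^d(1+R\dist{\theta k})^{-d-1})$. So Lemma \ref{lem:bohr} yields $\|\Sigma\|^2\lesssim R^db(R,R)=K(R)^2$. The norm is at most twice the numerical radius, which proves the first assertion. The second follows from $\|x\|_2^2\le\|x\|_\infty\tau(x)$.
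\end{proof}

We call a finite set $X\subset\Z$ \emph{almost commuting} if $\#(X-X)\lesssim\#X$ and if $m\cdot\theta m'$ is within $\frac1{12}$ of an integer for all $m,m'\in X$.

\begin{lem}\label{lem:energy}
If $X$ is almost commuting and $v=\sum_{m\in X}W_{2m}$, then $\|v\|_2^2=\#X$ and $\|v\|_4^4\gtrsim(\#X)^3$.
\end{lem}

\begin{proof}
We have $v^*v=\sum_{m,m'}\e(-2m\cdot\theta m')W_{2m'-2m}$, and each phase has real part at least $\frac12$. By the Cauchy--Schwarz inequality, $\|v^*v\|_2^2\ge(\#X)^4/(4\#(X-X))$.
\end{proof}

The next result is the localized form of Proposition \ref{prop:bern}.

\begin{prop}\label{prop:local}
Let $1\le S\le R$, and let $y\ge0$ have degree at most $CR$. Then
\begin{align}
\|y\|_\infty&\lesssim(R/S)^d\,\sup\{\tau(v^*yv):\ \|v\|_2\le1,\ \deg v\le S\},\label{local1}\\
\|y\|_\infty&\lesssim J(S,R)\,\sup\{\tau(v^*yv):\ \|v\|_2\le1,\ \spec v\subset B(S,R)\}.\label{local2}
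\end{align}
\end{prop}

\begin{proof}
Split a polynomial $\xi$ as $\sum_i\xi_i$ according to a partition of $\R$ into cubes of side $S$. Then $\xi_i=v_iW_{m_i}$ with $\deg v_i\le S$. For each $i$, there are $O((R/S)^d)$ indices $i'$ with $\tau(\xi_{i'}^*y\xi_i)\ne0$. Since $y\ge0$, it follows that $\tau(\xi^*y\xi)\lesssim(R/S)^d\sum_i\tau(v_i^*yv_i)$. This is \eqref{local1}.

For \eqref{local2}, let $X=B(cS,R/c)$, where $c>0$ is small and depends only on $d$ and $C$. By Lemma \ref{lem:bohr}, $X$ is almost commuting and $\#X\approx b(S,R)$. The element $v$ of Lemma \ref{lem:energy} is selfadjoint and has spectrum in $B(S,R)$. Write $v^2=\sum_ku_kW_k$ and $v_t=\alpha_t(v)$.

If $u_k\ne0$, then $\dist{\theta k}\le4c/R$. So $\|W_kyW_k^*-y\|_\infty\le\frac12\|y\|_\infty$ by \eqref{inner} and \eqref{bernstein}. Therefore
$$\Big\|\int_{\T}v_t^2\,y\,v_t^2\,dt\Big\|_\infty=\Big\|\sum_k|u_k|^2W_kyW_k^*\Big\|_\infty\ge\frac12\|v\|_4^4\|y\|_\infty\gtrsim(\#X)^3\|y\|_\infty .$$
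On the other hand, let $M=\sup_t\|v_tyv_t\|_\infty$. Then $0\le v_t^2yv_t^2\le Mv_t^2$ and $\int v_t^2\,dt=\#X$. Hence, by Proposition \ref{prop:bern},
$$(\#X)^2\|y\|_\infty\lesssim M\lesssim K(R)\sup_t\tau(v_tyv_t).$$
As $\|v_t\|_2^2=\#X$, this proves \eqref{local2}.
\end{proof}

It remains to show that Proposition \ref{prop:bern} is sharp for every $\theta$ and every $R$.

\begin{prop}\label{prop:extremal}
For every $R\ge1$ there is an almost commuting set $X\subset[-R,R]^d$ with $\#X\gtrsim K(R)$. Consequently, there is a polynomial $x_0$ with $\deg x_0\le2R$, $\|x_0\|_2=1$ and $\|x_0\|_r\approx K(R)^{\frac12-\frac1r}$ for $2\le r\le4$.
\end{prop}

\begin{proof}
\emph{Step 1.} Consider the lattice
$$\Lambda=\{(m/R,\,R(\theta m+k)):\ m,k\in\Z\}\subset\R\times\R$$
and the symmetric form $[(u,v),(u',v')]=u\cdot v'+u'\cdot v$. On $\Lambda$ this form equals $m\cdot k'+m'\cdot k$, so it is integral, unimodular and split over $\mathbb Q$. We claim that $\Lambda$ has a totally isotropic sublattice $\Lambda_0$ of rank $d$ with
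\begin{equation}\label{covol}
\covol\Lambda_0\lesssim1/b(R,R).
\end{equation}

Let $\lambda_1\le\dots\le\lambda_{2d}$ be the Euclidean successive minima of $\Lambda$, attained at independent vectors $f_1,\dots,f_{2d}$. The dual lattice is obtained from $\Lambda$ by exchanging $u$ and $v$. So Mahler's transference theorem \cite[Chapter VIII]{Cassels} gives $1\le\lambda_i\lambda_{2d+1-i}\le C_0$, with $C_0$ depending only on $d$.

Let $j\le d$ be the largest index with $\lambda_{j+1}>C_0\lambda_j$, and let $j=0$ if there is none. Then $\lambda_i\lesssim1$ for $i\le2d-j$, and $\lambda_i\gtrsim1$ for $i>j$. The standard bound for the number of lattice points in a ball \cite{BHW} gives
$$b(R,R)\lesssim\prod_{i=1}^{2d}(1+\lambda_i^{-1})\approx(\lambda_1\cdots\lambda_j)^{-1}.$$
For $i\le j$ and $i'\le2d-j$ we have
$$|[f_i,f_{i'}]|\le\lambda_j\lambda_{2d-j}\le C_0\lambda_j/\lambda_{j+1}<1,$$
so $[f_i,f_{i'}]=0$. Thus the rational span $U$ of $f_1,\dots,f_j$ is totally isotropic, and its orthogonal $U^\perp$ for the form is spanned by $f_1,\dots,f_{2d-j}$.

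The Gram matrix of the form on $f_{j+1},\dots,f_{2d-j}$ represents $U^\perp/U$, which is split by Witt's theorem. Its entries are bounded integers, so only finitely many matrices occur. Hence there are $d-j$ independent integer combinations of these vectors, with bounded coefficients, that span a totally isotropic space. Together with $f_1,\dots,f_j$ they generate a lattice $\Lambda_0$ with $\covol\Lambda_0\lesssim\lambda_1\cdots\lambda_j$. This proves the claim.

\emph{Step 2.} Let $\Gamma_0\subset\Z$ be the set of the $m$-coordinates of the points of $\Lambda_0$. Let $V$ be its real span, $\nu=\dim V$ and $\Gamma=V\cap\Z$. By isotropy, the lattice $\{k:(0,Rk)\in\Lambda_0\}$, of rank $d-\nu$, lies in the Euclidean orthogonal $V^\perp$. Its covolume is at least $\covol(V^\perp\cap\Z)=\covol\Gamma$. Again by isotropy, the real span of $\Lambda_0$ is
$$\{(u,Au+v):u\in V,\ v\in V^\perp\}$$
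for a skew-symmetric map $A:V\to V$. With $P=(1+A^{\rm t}A)^{1/4}$ we obtain
\begin{equation}\label{covol2}
\covol\Lambda_0\ge R^{d-2\nu}\,\covol\Gamma\,\covol\Gamma_0\,(\det P)^2 .
\end{equation}

Define a skew-symmetric form on $V$ by $\omega(m,m')=m\cdot\theta m'-R^{-2}\,m\cdot Am'$. If $m\in\Gamma$ and $(m'/R,R(\theta m'+k'))\in\Lambda_0$, then $\omega(m,m')=-m\cdot k'\in\mathbb Z$. So $\omega$ induces an alternating $\mathbb R/\mathbb Z$-valued form on the finite group $\Gamma/\Gamma_0$. A maximal isotropic subgroup equals its own annihilator, so its index is at most $[\Gamma:\Gamma_0]^{1/2}$. Its preimage $\Gamma_1\subset\Gamma$ satisfies
$$\omega(\Gamma_1,\Gamma_1)\subset\mathbb Z,\qquad(\covol\Gamma_1)^2\le\covol\Gamma\,\covol\Gamma_0 .$$

Let $X$ be the set of $m\in\Gamma_1$ such that $Pm$ has Euclidean norm at most $R/4$. Since $A$ commutes with $P$ and $\|AP^{-2}\|\le1$, we have $|m\cdot Am'|\le R^2/16$ for $m,m'\in X$. Covering the double of the ellipsoid by boundedly many translates of its half gives $\#(X-X)\lesssim\#X$. Thus $X$ is almost commuting. By Blichfeldt's principle, \eqref{covol2} and \eqref{covol},
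$$\#X\gtrsim\frac{R^\nu}{\det P\,\covol\Gamma_1}\ge\Big(\frac{R^d}{\covol\Lambda_0}\Big)^{\frac12}\gtrsim K(R).$$
This includes the case $\nu=0$, where $X=\{0\}$.

\emph{Step 3.} Let $x_0=(\#X)^{-1/2}\sum_{m\in X}W_{2m}$. Lemma \ref{lem:energy} gives $\|x_0\|_4^4\gtrsim K(R)$, and Proposition \ref{prop:bern} gives $\|x_0\|_\infty^2\lesssim K(R)$. The estimate for $\|x_0\|_r$ follows from
$$\|x_0\|_4^4\le\|x_0\|_r^r\|x_0\|_\infty^{4-r}\quad\text{and}\quad\|x_0\|_r^r\le\|x_0\|_\infty^{r-2}.\qedhere$$
\end{proof}

\section{Sufficient conditions}\label{sec:suff}

\begin{thm}\label{thm:suff}
If one of the conditions {\rm(a)}, {\rm(b)}, {\rm(c)} holds, then $T_\sigma$ is bounded on $L_p(\T_\theta)$ for every $\sigma\in S^n_{\rho,\delta}$.
\end{thm}

We first study one elementary operator. The main point is the estimate for $zz^*$ below. It is available because the frequencies in $B(S,S)$ almost commute with the coefficients.

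\begin{lem}\label{lem:elem}
Let $E$ be an elementary operator of scale $(S,R)$, or the adjoint of one. Then $\|E\|_{L_2\to L_2}\lesssim1$. If $\|x\|_\infty\le1$ and $z=Ex$, then $\|z\|_\infty^2\lesssim I(S,R)$, and for all $N\in\mathbb N$,
\begin{equation}\label{fejer}
\|\mathcal F_N(z^*z)\|_\infty+\|\mathcal F_N(zz^*)\|_\infty\lesssim J(S,\max\{N,S\}).
\end{equation}
If $E$ is scalar, then $J$ can be replaced by $I$ in \eqref{fejer}.
\end{lem}

\begin{proof}
The quantities $\|z\|_\infty$, $\|\mathcal F_N(z^*z)\|_\infty^{1/2}$ and $\|\mathcal F_N(zz^*)\|_\infty^{1/2}$ are translation invariant norms. By Lemma \ref{lem:adjoint} we may therefore assume that $E$ is elementary. The spectra of the terms $a_q\Delta_qx$ have bounded overlap, which gives the $L_2$-bound.

Let $\deg v\le S$. The same orthogonality and Lemma \ref{lem:square} yield
\begin{equation}\label{col}
\|zv\|_2^2\lesssim\sum_q\|(\Delta_qx)v\|_2^2\lesssim\|v\|_2^2 .
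\end{equation}
We claim that also
\begin{equation}\label{row}
\|vz\|_2\lesssim\|v\|_2\qquad\text{if }\spec v\subset B(S,S).
\end{equation}
For $k\in B(S,S)$ choose $t_k\equiv-\theta k$ modulo $\Z$ with $|t_k|\le1/S$. By \eqref{inner} and Taylor's formula,
$$va_q=\sum_k\widehat v(k)\,\alpha_{t_k}(a_q)W_k=\sum_\beta\frac{\partial^\beta a_q}{\beta!\,S^{|\beta|_1}}\,v_\beta,\qquad v_\beta=\sum_k(St_k)^\beta\,\widehat v(k)W_k .$$
Here $\|v_\beta\|_2\le\|v\|_2$. Using orthogonality, \eqref{bernstein} and Lemma \ref{lem:square}, we get
$$\|vz\|_2\lesssim\Big(\sum_q\|va_q\Delta_qx\|_2^2\Big)^{\frac12}\le\sum_\beta\frac{(2\pi C)^{|\beta|_1}}{\beta!}\Big(\sum_q\|v_\beta\Delta_qx\|_2^2\Big)^{\frac12}\lesssim\|v\|_2 .$$
This proves \eqref{row}. If $E$ is scalar, \eqref{row} holds for all $v$ of degree at most $S$, by the proof of \eqref{col}.

Proposition \ref{prop:local} for $y=z^*z$, together with \eqref{col}, gives $\|z\|_\infty^2\lesssim I(S,R)$. Next let $N'=\max\{N,S\}$ and $y=\mathcal F_N(zz^*)$, so that $\deg y\le N'$. We have
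$$\tau(v^*yv)=\int_{\T} F_N(s)\,\|\alpha_{-s}(v)^*z\|_2^2\,ds,$$
and $B(S,N')$ is a symmetric subset of $B(S,S)$. So \eqref{local2} and \eqref{row} give $\|y\|_\infty\lesssim J(S,N')$. The term $\mathcal F_N(z^*z)$ is treated in the same way with \eqref{col}. In the scalar case \eqref{local1} applies to both terms as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:suff}]
\emph{Step 1.} Fix $k,l$ in Lemma \ref{lem:decomp} and write $G_j=G_{j,k,l}$. By \eqref{inner}, the estimates of Lemma \ref{lem:elem} hold for $G_j$ and for $G_j^*$. Interpolation and duality give
\begin{equation}\label{single}
\|G_j\|_{L_p\to L_p}\lesssim I(2^{j\rho},2^j)^\gamma\le2^{-jn_F}.
\end{equation}
This proves the theorem under condition (a).

\emph{Step 2.} Let $\rho<1$. Assume either that (c) holds, or that $n=n_F$ and $\sigma$ is scalar. Put $\nu=-n/(2\gamma)$. In the first case $J(R^\rho,R)\lesssim R^{2\nu}$, and $\nu>0$ by Lemma \ref{lem:bohr}(iii). In the second case $I(R^\rho,R)\le R^{2\nu}$, with $2\nu=d(1-\rho)>0$.

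If $N\le2^j$ and $N'=\max\{N,2^{j\rho}\}$, then $2^{j\rho}\ge N'^\rho$. Since $J$ and $I$ are nonincreasing in their first variable, Lemma \ref{lem:elem} shows that for $z=G_jx$ with $\|x\|_\infty\le1$,
\begin{equation}\label{gain}
\|z\|_\infty\lesssim2^{j\nu},\qquad\|\mathcal F_N(z^*z)\|_\infty^{\frac12}+\|\mathcal F_N(zz^*)\|_\infty^{\frac12}\lesssim\max\{N,2^{j\rho}\}^{\nu}.
\end{equation}

For sequences $(x_j)$ indexed by a finite set of integers $j\ge j_0(k)$, consider the analytic family
$$\mathcal G_w(x_j)=\sum_j2^{-j\nu w}\,\widetilde{G_jx_j}.$$
For $\operatorname{Re}w=0$ it is bounded from $\ell_2(L_2)$ to $L_2(\mathcal N)$, because $G_j=\Pi_jG_j$.

Let $\operatorname{Re}w=1$, $\|x_j\|_\infty\le1$ and $z_j=2^{-j\nu w}G_jx_j$. Then $\widetilde z_j$ has mean zero and $\deg z_j\lesssim2^j$. Let $Q$ be a dyadic cube of side $2^{-i}$. For $j\le i$, \eqref{bernstein} and \eqref{gain} show that the oscillation of $\widetilde z_j$ on $Q$ is $O(2^{j-i})$. For $j>i$, the normalized indicator function of $Q$ is dominated by a fixed multiple of a translate of $F_{2^i}$. So \eqref{gain} gives
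$$\Big\|\frac1{|Q|}\int_Q\widetilde z_j^{\,*}\,\widetilde z_j\Big\|_\infty^{\frac12}+\Big\|\frac1{|Q|}\int_Q\widetilde z_j\,\widetilde z_j^{\,*}\Big\|_\infty^{\frac12}\lesssim2^{-\nu(j-i)}+2^{-\nu(1-\rho)j}.$$
These bounds are summable in $j$, uniformly in $i$. Thus $\mathcal G_w$ is bounded from $\ell_\infty(L_\infty)$ to $\BMO$.

For $p>2$, interpolation at $w=2\gamma$ by means of \eqref{musat} now gives
$$\Big\|\sum_{j\ge j_0(k)}2^{jn}G_jx\Big\|_p\lesssim\Big(\sum_j\|\Pi_jx\|_p^p\Big)^{\frac1p}\lesssim\|x\|_p .$$
The last inequality follows by interpolation between $p=2$ and $p=\infty$. For $p<2$ we apply the same argument to the $G_j^*$. By the first inequality in \eqref{single}, each term $2^{jn}G_j$ with $j<j_0(k)$ has norm $O(1)$. The total is $O(\log(2+|k|))$, which is summable against $|c_{k,l}|$.

\emph{Step 3.} Assume (b). Then $\sigma(\xi)=\sum_k\sigma_k(\xi)W_k$, where the $\sigma_k$ are scalar symbols whose seminorms decrease rapidly in $k$. For $\rho<1$ we apply Step 2 to each $\sigma_k$; its bound involves only finitely many seminorms. For $\rho=1$ the $\sigma_k$ are Mikhlin multipliers. They are bounded on $L_p(\T;L_p)$ because $L_p$ is a UMD space \cite{Zim}, and hence on $L_p$ through the map $x\mapsto\widetilde x$.

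Finally, assume (c) with $\rho=1$. By Lemma \ref{lem:bohr}(iii), either $n<0$, which is case (a), or $n=0$ and $\theta$ is rational. In the latter case there are unitary matrices $w_m$ satisfying the same relations as the $W_m$. The map $W_m\mapsto\e(m\cdot s)w_m$ is a trace preserving embedding into matrix-valued functions on $\T$, and it commutes with translations. It turns $T_\sigma$ into a finite matrix of classical operators of class $S^0_{1,\delta}$, and these are bounded on $L_p(\T)$ by the commutative theorem.
\end{proof}

\section{Necessary conditions}\label{sec:nec}

\begin{thm}\label{thm:nec}
If $T_\sigma$ is bounded on $L_p(\T_\theta)$ for every $\sigma\in S^n_{\rho,\delta}$, then one of the conditions {\rm(a)}, {\rm(b)}, {\rm(c)} holds.
\end{thm}

We test on the following operators. Fix $L\in\mathbb N$, scales $1\le S\le R$, and a nonempty set $F\subset\Z\cap[-S,S]^d$. For $1\le l\le L$ put
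$$R_l=2^lR,\qquad S_l=2^{l\rho}S,\qquad\xi_l=(30R_l,0,\dots,0).$$
Let $\psi\in C_c^\infty((-1,1)^d)$ be nonnegative with $\sum_q\psi(\cdot-q)=1$. Let $\psi'\in C_c^\infty((-3,3)^d)$ be real and equal to $1$ on $[-2,2]^d$. Denote by $\Delta_{l,q}$ and $\Delta'_{l,q}$ the corresponding multipliers at scale $S_l$. For a class $c\in\Z/6\Z$, let
$$Q_l^c=\{q\in c:|S_lq-\xi_l|\le4R_l\}.$$
A \emph{test operator} is an operator
\begin{equation}\label{test}
T=\sum_{l=1}^L\Big(\frac{S_l}{R_l}\Big)^{d\gamma}\sum_{q\in Q_l^c}\omega_{l,q}\,W^*_{m_{l,q}}\Delta'_{l,q},\qquad|\omega_{l,q}|\le1,\quad m_{l,q}\in F.
\end{equation}
The adjoint of $W_m^*\Delta'_{l,q}$ has the symbol $W_m\psi'((\xi+m)/S_l-q)$. So both $T$ and $T^*$ have symbols $\sigma$ supported in the disjoint shells $22R_l\le|\xi|\le38R_l$. On the $l$-th shell,
\begin{equation}\label{testsymbol}
\|\partial^\beta D_\xi^\kappa\sigma(\xi)\|_\infty\le C_{\beta,\kappa}\Big(\max_{m\in F}|m|\Big)^{|\beta|_1}\Big(\frac{S_l}{R_l}\Big)^{d\gamma}S_l^{-|\kappa|_1}.
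\end{equation}
Let $\mathfrak N_p$ be the supremum of the $L_p$-norms of the test operators. Put
$$\phi_F(s)=\frac1{\#F}\sum_{m\in F}\e(m\cdot s),\qquad\eta=\max_l\,S_l^{-d}\sum_{|k|\le2S_l}|\phi_F(\theta k)|^2 .$$

\begin{prop}\label{prop:lower}
For $2<p<\infty$ we have
$$\mathfrak N_p\gtrsim(L/\Xi)^\gamma,\qquad\text{where}\quad\Xi=1+C_L\Big(\eta+\frac{(R/S)^d}{J(S,R)}\Big).$$
Here $C_L$ depends only on $d$ and $L$, and the implicit constant does not depend on $L$, $F$ or $\theta$.
\end{prop}

The proof uses random polynomials. If the $\omega_i$ are independent, and either all uniform on the unit circle or all standard complex Gaussian, then expanding the fourth power gives
\begin{equation}\label{four}
\E\Big\|\sum_i\omega_iu_i\Big\|_4^4\le\Big\|\sum_iu_i^*u_i\Big\|_2^2+\Big\|\sum_iu_iu_i^*\Big\|_2^2 .
\end{equation}

\begin{lem}\label{lem:gauss}
Let $\chi$ be a finitely supported probability on $\Z$, and put $\widehat\chi(s)=\sum_m\chi(m)\e(m\cdot s)$. Let $g=\sum_m\chi(m)^{1/2}\zeta_mW_m$, with independent standard complex Gaussians $\zeta_m$.
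\begin{enumerate}[\rm(i)]
\item We have $\E g^*g=\E gg^*=1$. For $r=2$ and $r=4$, both $\E\|gx\|_r^4$ and $\E\|xg\|_r^4$ are at most $2\|x\|_r^4$.
\item Let $y\ge0$. The $k$-th Fourier coefficient of $gyg^*$, or of $g^*yg$, has mean of modulus at most $|\widehat\chi(\theta k)|\,\tau(y)$, and variance at most $\|\chi\|_\infty\|y\|_2^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from \eqref{four} and the formula for Gaussian fourth moments. In (ii), the coefficient of $gyg^*$ is $\sum_{m,m'}c_{m,m'}\zeta_m\overline{\zeta_{m'}}$, where
$$|c_{m,m'}|^2=\chi(m)\chi(m')\,|\widehat y(k-m+m')|^2,\qquad c_{m,m}=\chi(m)\,\e(m\cdot\theta k)\,\widehat y(k).$$
Its mean is $\sum_mc_{m,m}$, its variance is $\sum_{m,m'}|c_{m,m'}|^2$, and $|\widehat y(k)|\le\tau(y)$. The case of $g^*yg$ is symmetric.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
\emph{Step 1.} Write $K=K(R)$, and let $x_0$ be as in Proposition \ref{prop:extremal}. Put $R_0=R$ and $\xi_0=0$. For $0\le l\le L$, let $\chi_l(m)$ be the probability proportional to $\chi((m-\xi_l)/R_l)$, where $\chi\in C_c^\infty((-1,1)^d)$ is nonnegative and equals $1$ on $[-\frac12,\frac12]^d$. Then
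$$\|\chi_l\|_\infty\lesssim R_l^{-d},\qquad|\widehat\chi_l(s)|\lesssim(1+R_l\dist s)^{-d-1}.$$
Let $g_0,\dots,g_L$ be independent Gaussian polynomials associated with these probabilities, and set
$$h=g_0x_0,\qquad w_l=hg_l,\qquad w=\sum_{l=1}^Lw_l .$$
Jensen's inequality, applied first to $ww^*$ and then to $h^*h$, gives for $2<p\le4$
\begin{equation}\label{wbig}
(\E\|w\|_p^p)^{\frac1p}\ge L^{\frac12}(\E\|h\|_p^p)^{\frac1p}\ge L^{\frac12}\|x_0\|_p\gtrsim L^{\frac12}K^\gamma .
\end{equation}
Now take the $\omega_{l,q}$ uniform on the unit circle and the $m_{l,q}$ uniform on $F$, all variables being independent. For a class $c$ and scalars $\lambda_1,\dots,\lambda_L$ define
$$v^c_\lambda=\sum_l\lambda_l\sum_{q\in Q_l^c}\overline{\omega_{l,q}}\,W_{m_{l,q}}f_{l,q},\qquad f_{l,q}=\Delta_{l,q}w_l .$$
By orthogonality,
\begin{equation}\label{v2}
\E\|v^c_\lambda\|_2^2\le\sum_l|\lambda_l|^2 .
\end{equation}

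\emph{Step 2.} We claim that
\begin{equation}\label{v4}
\E\|v_\lambda^c\|_4^4\lesssim K\,\Xi\,\sum_l|\lambda_l|^4\Big(\frac{S_l}{R_l}\Big)^d .
\end{equation}
Let $Y_l=\sum_{q\in Q_l^c}f_{l,q}^*f_{l,q}$ and $Z_l=\sum_{q\in Q_l^c}f_{l,q}f_{l,q}^*$. Let $\Phi$ be the average of the maps $y\mapsto W_myW_m^*$ over $m\in F$. It is the multiplier with symbol $\phi_F(\theta k)$.

Apply \eqref{four} to $u_{l,q}=\lambda_lW_{m_{l,q}}f_{l,q}$, and then average over the $m_{l,q}$. The mean of $\sum u_{l,q}u_{l,q}^*$ is $\sum_l|\lambda_l|^2\Phi Z_l$. Its variance in $L_2$ is at most $\sum\|u_{l,q}\|_4^4$, which by positivity is at most $\|\sum u_{l,q}^*u_{l,q}\|_2^2$. Hence
\begin{equation}\label{split}
\E\|v_\lambda^c\|_4^4\le2\,\E\Big\|\sum_l|\lambda_l|^2Y_l\Big\|_2^2+\E\Big\|\sum_l|\lambda_l|^2\Phi Z_l\Big\|_2^2 .
\end{equation}

We use the following observation. If $y\ge0$, $0\le Y\lesssim A_{S_l}(y)$ and $\deg Y\le2S_l$, then $\|Y\|_2^2\lesssim\tau(YA_{S_l}(y))$, and so
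\begin{equation}\label{lowfreq}
\|Y\|_2^2\lesssim\sum_{|k|\le2S_l}|\widehat y(k)|^2 .
\end{equation}
By Lemma \ref{lem:square}, this applies to $Y_l$ with $y=g_l^*h^*hg_l$, and to the conditional expectations of these two elements given $h$. We have $\E\|h\|_4^4\lesssim K$ and $\E\|h\|_2^4\le2$. So Lemmas \ref{lem:gauss} and \ref{lem:bohr}(i) give
$$\E\|Y_l\|_2^2\lesssim K(S_l/R_l)^d+b(S_l,R_l),\qquad\E\|\E(Y_l\,|\,h)\|_2^2\lesssim b(S_l,R_l).$$
The $Y_l$ are conditionally independent given $h$. Therefore
$$\E\Big\|\sum_l|\lambda_l|^2Y_l\Big\|_2^2\lesssim K\sum_l|\lambda_l|^4\Big(\frac{S_l}{R_l}\Big)^d+\Big(\sum_l|\lambda_l|^2\Big)^2b(S_L,R).$$

Inequality \eqref{lowfreq} also applies to $\Phi Z_l$, with $y=\Phi(g_0y_lg_0^*)$ and $y_l=x_0g_lg_l^*x_0^*$. Here $\E\|y_l\|_2^2\lesssim K$ and $\E\tau(y_l)^2\le2$. Lemma \ref{lem:gauss}(ii) for $g_0$ gives
$$\E\|\Phi Z_l\|_2^2\lesssim\sum_{|k|\le2S_l}|\phi_F(\theta k)|^2\big(KR^{-d}+|\widehat\chi_0(\theta k)|^2\big)\lesssim\eta K(S_L/R)^d+b(S_L,R).$$
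Finally, up to factors depending only on $d$ and $L$, we have $S_L\lesssim S$ and
$$b(S_L,R)\lesssim\frac K{J(S,R)},\qquad\Big(\sum_l|\lambda_l|^2\Big)^2\lesssim\Big(\frac RS\Big)^d\sum_l|\lambda_l|^4\Big(\frac{S_l}{R_l}\Big)^d .$$
Substituting these estimates in \eqref{split}, we get \eqref{v4}.

\emph{Step 3.} Let $2<p\le4$. Interpolating the linear map $\lambda\mapsto v^c_\lambda$ between \eqref{v2} and \eqref{v4}, with parameter $4\gamma$, gives
$$(\E\|v_\lambda^c\|_p^p)^{\frac1p}\lesssim(K\Xi)^\gamma\Big(\sum_l\big|\lambda_l(S_l/R_l)^{d\gamma}\big|^p\Big)^{\frac1p}.$$
Choose $\lambda_l=(R_l/S_l)^{d\gamma}$, and let $T^c$ be the random test operator \eqref{test}. The spectrum of $W_{m_{l,q}}f_{l,q}$ lies in $S_l(q+[-2,2]^d)$. On this cube the symbol of $\Delta'_{l,q}$ equals $1$, and those of the other multipliers in $T^c$ vanish. Hence $T^cv_\lambda^c=\sum_l\sum_{q\in Q_l^c}f_{l,q}$.

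The spectrum of $w_l$ lies within $3R_l$ of $\xi_l$, so summing over the $6^d$ classes gives $w=\sum_cT^cv^c_\lambda$. By \eqref{wbig},
$$L^{\frac12}K^\gamma\lesssim\mathfrak N_p\,(K\Xi)^\gamma L^{\frac1p},$$
which is the assertion.

For $p>4$, replace $\gamma$ in \eqref{test} by a complex number $z$. For $\operatorname{Re}z=0$ the operator is bounded on $L_2$ by orthogonality. For $\operatorname{Re}z=\gamma$ its norm on $L_p$ is at most $\mathfrak N_p$. Stein's interpolation theorem at $z=\frac14$ gives $\mathfrak N_4\lesssim\mathfrak N_p^{1/(4\gamma)}$, and the case $p=4$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nec}]
By the closed graph theorem, bounded sets of symbols give uniformly bounded operators. Take $S=R^\rho$, so that $S_l=R_l^\rho$. We use test operators if $p>2$, and their adjoints if $p<2$. Thus we may assume $p>2$.

Suppose that $n>n_F$. Take $L=1$ and $F=\{0\}$. By \eqref{testsymbol}, the symbols of $R^{n-n_F}T$ are scalar and form a bounded subset of $S^n_{\rho,\delta}$. Proposition \ref{prop:lower} gives
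$$R^{n-n_F}\lesssim1+\Big(\frac{R^{d(1-\rho)}}{J(R^\rho,R)}\Big)^\gamma .$$
The left side tends to infinity, so the term $1$ can be absorbed for large $R$. What remains is (c).

Suppose now that $n=n_F$, that $\delta>0$, and that (c) fails. Then $J(R^\rho,R)/R^{d(1-\rho)}\to\infty$ along a sequence $R\to\infty$. By Lemma \ref{lem:bohr}(ii), there is a basis vector $\mathbf e$ with $\theta\mathbf e\notin\mathbb Q^d$. Fix $L$ and $H$ in $\mathbb N$, and let $F=\{0,\mathbf e,\dots,(H-1)\mathbf e\}$.

As soon as $R^\delta\ge H$, \eqref{testsymbol} shows that the symbols of the test operators lie in a bounded subset of $S^{n_F}_{\rho,\delta}$ that does not depend on $L,H,R$. So $\mathfrak N_p\lesssim1$. On the other hand,
$$|\phi_F(\theta k)|^2=H^{-2}\sum_{0\le i,i'<H}\e\big((i-i')\,\mathbf e\cdot\theta k\big).$$
The terms with $i\ne i'$ are nontrivial characters of $\Z$, and their averages over large cubes tend to zero. Since $\rho\ge\delta>0$, we have $S\to\infty$, and so $\eta\to4^d/H$. Taking $H\ge4^dC_L$ and then $R$ large in the sequence, we get $\Xi\le3$. Proposition \ref{prop:lower} gives $L^\gamma\lesssim1$ for every $L$, a contradiction.
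\end{proof}

\section{Applications}\label{sec:app}

We say that a symbol class is $L_p$-bounded if all the associated operators are bounded on $L_p$. By Lemma \ref{lem:bohr}, the case $\rho=1$ of the main result reads as follows.

\begin{cor}
For $0<\delta<1$, the class $S^0_{1,\delta}$ is $L_p$-bounded on $\T_\theta$ if and only if $\theta$ is rational.
\end{cor}

\subsection{Applications to two-dimensional and generic tori}
Let $d=2$ and $\vartheta=\theta_{12}$. The irrationality exponent $\mu\in[2,\infty]$ of an irrational $\vartheta$ is the infimum of the $t$ such that
\begin{equation}\label{DC}
\inf_{a\in\mathbb Z,\ q\ge1}q^t\,|\vartheta-a/q|>0 .
\end{equation}

\begin{thm}
Let $\vartheta$ be irrational and $n=-2(1-r)\gamma$ with $r\le1$. Then $S^n_{\rho,\delta}$ is $L_p$-bounded on $\mathbb T^2_\theta$ if and only if one of the following holds:
\begin{itemize}
\item $r<\rho$;
\item $r=\rho$ and $\delta=0$;
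\item $r>0$ and \eqref{DC} holds with $t=1/r$.
\end{itemize}
In particular, the critical order is $-2(1-\max\{\rho,1/\mu\})\gamma$.
\end{thm}

\begin{proof}
If $r=\rho=0$, then $\delta=0$. So it suffices to show, for $r\ge\rho$ and $r>0$, that (c) is equivalent to $\dist{q\vartheta}\gtrsim q^{1-1/r}$ for $q\ge1$. Let $b_1(S,R)$ be the number of integers $a$ with $|a|\le S$ and $\dist{a\vartheta}\le1/R$. Then $b=b_1^2$, and (c) becomes
\begin{equation}\label{c2}
\frac{R\,b_1(R,R)}{b_1(R^\rho,R)^2}\lesssim R^{2-2r}.
\end{equation}

Assume the Diophantine condition. Then $r\le\frac12$ by Dirichlet's theorem. For $R>2$, the number $N=b_1(R,R)$ counts the points of the unimodular lattice $\{(a/R,R(a\vartheta-k)):a,k\in\mathbb Z\}$ in $[-1,1]^2$. If these points are not collinear, then $N\lesssim1\le R^{1-2r}$. If they are collinear and $N>1$, they are multiples of one vector. So there is $q\ge1$ with $q\lesssim R/N$ and $\dist{q\vartheta}\lesssim1/(RN)$. The Diophantine condition then gives $(R/N)^{1-1/r}\lesssim1/(RN)$, that is, $N\lesssim R^{1-2r}$. In both cases \eqref{c2} follows.

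Assume that the condition fails. Then there are denominators $q\to\infty$ of convergents of $\vartheta$ with $\dist{q\vartheta}=\varepsilon_qq^{1-1/r}$ and $\varepsilon_q\to0$. Define $R\ge q$ by $R^2=q/\dist{q\vartheta}$. Counting the multiples of $q$ gives $b_1(R,R)\ge R/q$. Since $\dist{a\vartheta}\ge\frac1{2q}$ for $0<|a|<q$, we also have $b_1(R^\rho,R)\lesssim1+R^\rho/q$. So the left side of \eqref{c2} is at least a constant times
$$\min\{R^2/q,\ qR^{2-2\rho}\}\ge R^{2-2r}\min\{\varepsilon_q^{-r},\,q\}.$$
Thus \eqref{c2} fails.
\end{proof}

\begin{thm}
Let $d\ge2$. For almost every $\theta$, the class $S^n_{\rho,\delta}$ is $L_p$-bounded if $n<-d\min\{1-\rho,\frac12\}\gamma$, and it is not if $n>-d\min\{1-\rho,\frac12\}\gamma$.
\end{thm}

\begin{proof}
Let the entries $\theta_{ij}$, $i<j$, be independent and uniform on $[0,1]$. Then $\E\,\e(k\cdot\theta m)$ equals $1$ if $k$ and $m$ are linearly dependent, and $0$ otherwise. For an integer $N\ge2$ we have $b(2N,2N)\lesssim N^{-d}\sum_{|m|\le2N}F_N(\theta m)$. Counting dependent pairs, we get
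$$\E\,b(2N,2N)\lesssim N^{-d}\Big(N^d+\sum_{0<|m|\le2N}\frac{N^2}{|m|^2}\Big)\lesssim\log N .$$
The Borel--Cantelli lemma along powers of $2$ gives $b(R,R)\lesssim(\log R)^3$ for $R\ge2$, almost surely. As $1\le b(R^\rho,R)\le b(R,R)$, it follows that $J(R^\rho,R)=R^{d/2+o(1)}$. Now apply Theorems \ref{thm:suff} and \ref{thm:nec}.
\end{proof}

\subsection{Applications to quantum Euclidean spaces}
Let $\Theta$ be a real skew-symmetric matrix. The von Neumann algebra $\mathcal R_\Theta$ is generated by unitaries $\lambda(\xi)$, $\xi\in\R$, with $\lambda(\xi)\lambda(\xi')=\e(\frac12\xi\cdot\Theta\xi')\lambda(\xi+\xi')$. Its trace is given by $\tau_\Theta(\int f(\xi)\lambda(\xi)\,d\xi)=f(0)$. Translations and the classes $S^n_{\rho,\delta}(\mathcal R_\Theta)$ are defined as before, and
$$\Psi_\sigma\Big(\int f(\xi)\lambda(\xi)\,d\xi\Big)=\int\sigma(\xi)f(\xi)\lambda(\xi)\,d\xi ;$$
see \cite{GJP}.

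\begin{thm}\label{thm:moyal}
Let $\Theta\ne0$ and $\rho>0$. Then $S^n_{\rho,\delta}(\mathcal R_\Theta)$ is $L_p$-bounded if and only if $n<n_F$.
\end{thm}

\begin{proof}
\emph{Step 1.} Lemmas \ref{lem:square}, \ref{lem:adjoint} and \ref{lem:decomp} hold on $\mathcal R_\Theta$ with the same proofs, with $\lambda(Sk)$ in place of $W_m$. An elementary operator is bounded on $L_2$ by orthogonality, and
$$\|Ex\|_\infty\le\Big\|\sum_qa_qa_q^*\Big\|_\infty^{\frac12}\Big\|\sum_q(\Delta_qx)^*\Delta_qx\Big\|_\infty^{\frac12}\lesssim(R/S)^{\frac d2}\|x\|_\infty .$$
Hence $\|G_j\|_{L_p\to L_p}\lesssim2^{-jn_F}$, and the class is $L_p$-bounded for $n<n_F$.

\emph{Step 2.} For the converse we restrict to a lattice. Let $\varepsilon>0$ and $\theta=\varepsilon^2\Theta$, and define $\pi:\mathcal A_\theta\to\mathcal R_\Theta$ by $\pi(W_m)=\lambda(\varepsilon m)$. Let $\sigma=\sum_k\sigma_kW_k$ be a finite sum with scalar $\sigma_k\in C_c^\infty(\R)$, and put $\sigma^\varepsilon(\xi)=\pi(\sigma(\xi/\varepsilon))$. We claim that
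\begin{equation}\label{restrict}
\|T_\sigma\|_{L_p\to L_p}\le\|\Psi_{\sigma^\varepsilon}\|_{L_p\to L_p}.
\end{equation}
Choose Schwartz elements $h_j\in\mathcal R_\Theta$ with $\|h_j\|_p=1$ and frequencies in $|\xi|\le1/j$. A smooth multiplier that vanishes at the origin has norm $O(1/j)$ on such elements. Hence $\|\alpha_s(h_j)-h_j\|_p\to0$ for each $s$, and for every polynomial $x$,
$$\|\Psi_{\sigma^\varepsilon}(\pi(x)h_j)-\pi(T_\sigma x)h_j\|_p\to0 .$$

An ultrapower of $L_p(\mathcal R_\Theta)$ is a Haagerup $L_p$-space, compatibly with products and with the maps $h\mapsto|h|^p$ \cite{Raynaud}. By the analogue of \eqref{inner}, the element $h=(h_j)$ commutes there with $\pi(\mathcal A_\theta)$. So
$$\|\pi(x)h\|_p^p=\operatorname{tr}\big(\pi(|x|^p)\,|h^*|^p\big).$$
The state $y\mapsto\operatorname{tr}(\pi(y)|h^*|^p)$ on $\mathcal A_\theta$ is translation invariant, so it equals $\tau$. Thus $\|\pi(x)h\|_p=\|x\|_p$, and \eqref{restrict} follows.

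\emph{Step 3.} Suppose that $S^{n_F}_{\rho,0}(\mathcal R_\Theta)$ is $L_p$-bounded. Fix $L,H\in\mathbb N$, a number $R'\ge1$, and a basis vector $\mathbf e$ with $\Theta\mathbf e\ne0$. For small $\varepsilon$, take
$$R=R'/\varepsilon,\qquad S=R'^\rho/\varepsilon,\qquad F=\big\{i\lfloor(\varepsilon H)^{-1}\rfloor\mathbf e:\ 0\le i<H\big\}.$$
Let $\sigma$ be the symbol of a test operator or of its adjoint. By \eqref{testsymbol}, $\sigma^\varepsilon$ lies in a fixed bounded subset of $S^{n_F}_{\rho,0}(\mathcal R_\Theta)$. The closed graph theorem, \eqref{restrict} and Proposition \ref{prop:lower} give $L\lesssim\Xi$.

Let $k\ge2$ be the rank of $\Theta$. For $S'\ge1$, as $\varepsilon\to0$,
$$\varepsilon^d\,b(S'/\varepsilon,R'/\varepsilon)\longrightarrow\operatorname{vol}\{\xi:|\xi|\le S',\ |\Theta\xi|\le1/R'\}\approx S'^{\,d-k}R'^{\,-k},$$
with constants depending on $\Theta$. Therefore $(R/S)^d/J(S,R)\approx R'^{-\rho k}$ for small $\varepsilon$. The sums defining $\eta$ are Riemann sums, and they converge to
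$$\int_{|\xi|\le2}\Big|\frac1H\sum_{0\le i<H}\e\Big(\frac iH\,(2^lR')^\rho\,\mathbf e\cdot\Theta\xi\Big)\Big|^2d\xi .$$
Since $\rho>0$, this tends to $4^d/H$ as $R'\to\infty$. Choosing $H$, then $R'$, and then $\varepsilon$, we get $\Xi\le3$ for any given $L$. This is a contradiction. As $S^{n_F}_{\rho,0}\subset S^n_{\rho,\delta}$ for $n\ge n_F$, the proof is complete.
\end{proof}

\end{document}
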